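\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cusp}{\mathrm{cusp}}
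\DeclareMathOperator*{\colim}{colim}

\title[High-degree cohomology over number rings]{High-degree cohomology of\\ general linear groups over number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the top-degree rational cohomology of $\SL(M)$ for a projective module $M$ over any number ring, and solve the corresponding problem of Lee and Szczarba for congruence subgroups. If the ring has class number $h$ and infinitely many units, we show that the cohomology in any fixed codimension has dimension $p(n)(h-1)^n$ in large rank $n$, for a polynomial $p$. These results follow from a decomposition of Steinberg homology, valid in all degrees and at all levels, which we obtain from the reductive Borel--Serre spaces.
\end{abstract}

\maketitle

\section{Introduction}

Randal-Williams \cite{RW} has shown that over a Dedekind domain $\cO$, homological stability for general linear groups and for the reductive Borel--Serre spaces of \cite{CJ} is governed by a Koszul algebra $A_\cO$ built from the class group. The $E_1$-homology of the reductive Borel--Serre spaces consists of the Steinberg homology groups $H_i(\GL(M);\St(M))$, and the main input about these in \cite{RW} is a surjection
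\begin{equation}\label{eq:CFP}
\bigoplus_{\rk(M)=n} H_0(\GL(M);\St(M)) \longrightarrow \Tor^{A_\cO}_{n,n}(\bZ,\bZ).
\end{equation}
Our goal is to find out what the Steinberg homology groups are, rationally, when $\cO$ is a number ring. We will see that \eqref{eq:CFP} is usually a rational isomorphism, and that in each degree $i$ there is a stability pattern whose form is dictated by the class group.

\subsection{Steinberg homology of number rings}

Let $F$ be a number field with ring of integers $\cO$, class number $h$, and $r=r_1+r_2$ archimedean places. Thus $r\geq 2$ unless $F$ is $\bQ$ or imaginary quadratic. There are $h$ isomorphism classes of projective $\cO$-modules $M$ of each rank $n\geq1$. Write $T(M)$ for the Tits building of $F\otimes_\cO M$, and $\St(M)=\widetilde H_{n-2}(T(M);\bZ)$. Let $\nu=\nu_n$ be the virtual cohomological dimension of $\SL(M)$. For $\Gamma\leq\SL(M)$ of finite index, Borel--Serre duality \cite{BS} gives
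$$H^{\nu-i}(\Gamma;\bQ)\cong H_i(\Gamma;\St(M)\otimes\bQ).$$

\subsection{Earlier results}

Lee and Szczarba \cite{LS} proved that $H^\nu(\SL_n(\cO);\bQ)=0$ for $n\geq2$ if $\cO$ is Euclidean. Church, Farb, and Putman \cite{CFP} proved the same if $h=1$ and $r_1>0$. They also constructed the surjection which is identified with \eqref{eq:CFP} in \cite{RW}, and so obtained the lower bound
$$\dim H^\nu(\SL_n(\cO);\bQ)\geq (h-1)^{n-1}.$$
Miller, Patzt, Wilson, and Yasaki \cite{MPWY} found further classes for three imaginary quadratic fields.

In positive codimension, it was conjectured in \cite{CFPconj} that $H^{\nu-i}(\SL_n(\bZ);\bQ)=0$ for $n>i+1$. This was proved for $i\leq2$ in \cite{CP,BMPSW}, and Deng \cite{Deng} has announced a proof for all $i$. The analogue for $i=1$ holds for the Gaussian and Eisenstein integers \cite{KMPW}.

For the level $p$ subgroup $\Gamma_n(p)\leq\SL_n(\bZ)$, Lee and Szczarba conjectured that the top cohomology is the top homology of the quotient of the building. Miller, Patzt, and Putman \cite{MPP} showed that it always surjects onto this, but that the conjecture holds only for $p\leq5$. See \cite{Pal,Scalamandre} for recent work over other number rings, and \cite{Harder,LSch} for ranks 2 and 3.

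\subsection{The top degree}

If $F$ is imaginary quadratic and $\psi$ is a character of $\cO^\times$, write
$$b_\psi:=\sum_{\rk(M)=2}\dim H^1_\cusp(\GL(M);\psi\circ\det).$$

\begin{thm}\label{thm:Top}
If $r\geq2$ and $M$ has rank $n\geq2$, then
$$\dim H^\nu(\SL(M);\bQ)=(h-1)^{n-1}.$$
If $F$ is imaginary quadratic, then
$$1+\sum_{[M]\neq0}\dim H^\nu(\SL(M);\bQ)\,x^{\rk(M)}=\frac{1+x}{1-(h-1)x-b_1x^2(1+x)}+\sum_{\psi\neq1}\frac{b_\psi x^2}{1-b_\psi x^2}.$$
\end{thm}

In particular \eqref{eq:CFP} is a rational isomorphism if $r\geq2$. Remark \ref{rem:EachM} separates the contributions of the different $M$ in the second formula. For congruence subgroups we have the following.

\begin{thm}\label{thm:Congruence}
Let $M$ have rank $n\geq2$.
\begin{enumerate}[(i)]
\item For every congruence subgroup $\Gamma\leq\SL(M)$ the natural map
$$H^\nu(\Gamma;\bQ)\cong H_0(\Gamma;\St(M)\otimes\bQ)\longrightarrow\widetilde H_{n-2}(\Gamma\backslash T(M);\bQ)$$
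is surjective. If $r\geq2$ then it is an isomorphism.
\item Let $F=\bQ$, $m\geq3$, and $c=\varphi(m)/2$. Put $t_n=\dim H^\nu(\Gamma_n(m);\bQ)$, and let $f_n$ be the index of the upper triangular subgroup in $\GL_n(\bZ/m)$. Put $\beta_n=\dim H^{n-1}_\cusp(\Gamma_n(m);\bC)$ for $n=2,3$, and $\beta_n=0$ otherwise. Then
$$1+c\sum_{n\geq1}t_n\frac{x^n}{f_n}=\Big(1+c\sum_{n\geq1}\big((-1)^n-\beta_n\big)\frac{x^n}{f_n}\Big)^{-1}.$$
\end{enumerate}
\end{thm}

So the rational form of the Lee--Szczarba conjecture holds at all levels when $\cO^\times$ is infinite. Over $\bZ$, the top cohomology in every rank is determined by that in ranks 2 and 3.

\subsection{The stability statement}

\begin{thm}\label{thm:Stab}
Suppose that $r\geq2$. Let $i\geq0$, and let $M$ have rank $n$.
\begin{enumerate}[(i)]
\item If $h\geq2$, there is a polynomial $p_i$ of degree exactly $i$, depending only on $F$ and $i$, such that
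$$\dim H^{\nu-i}(\SL(M);\bQ)=p_i(n)(h-1)^n\quad\text{for all } n>2i.$$
\item If $h=1$, then $H^{\nu-i}(\SL_n(\cO);\bQ)=0$ for $n>3i+1$.
\item If $F$ has narrow class number 1 and $r\geq4$, then $H^{\nu-i}(\SL_n(\cO);\bQ)$ vanishes for $n>i+1$, and does not vanish for $n=i+1$.
\end{enumerate}
\end{thm}

The range in (iii) is the one conjectured for $\bZ$ in \cite{CFPconj}. In Section \ref{sec:Examples} we will see that the range in (ii) is sharp for $\bQ(\sqrt{29})$, whose ring of integers is Euclidean. For imaginary quadratic fields we obtain stability only for $\GL$.

\begin{thm}\label{thm:ImagQuad}
Let $F$ be imaginary quadratic. For each $i$ the series
$$\sum_{[M]\neq0}\dim H^{\nu-i}(\GL(M);\bQ)\,x^{\rk(M)}$$
is a polynomial divided by a power of $1-(h-1)x-b_1x^2(1+x)$. If $h=1$ then $H^{\nu-i}(\GL_n(\cO);\bQ)=0$ for $n>7i+1$.
\end{thm}

\subsection{Reductive Borel--Serre spaces and the generic statement}

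From now on coefficients are complex. Let $\cD_n=\GL_n(F\otimes\bR)/K_\infty\bR_{>0}$, with $K_\infty$ the standard maximal compact subgroup. For $K\leq\GL_n(\bA_f)$ compact open, put
$$X_{n,K}=\GL_n(F)\backslash(\cD_n\times\GL_n(\bA_f)/K),$$
and let $\widehat X_{n,K}$ be its reductive Borel--Serre compactification. We obtain admissible representations of $\GL_n(\bA_f)$,
$$\cH_n^d:=\colim_K H^d(\widehat X_{n,K}),\qquad \cS_n^i:=\colim_K H_c^{i+n-1}(X_{n,K}).$$
By \cite{BS} we have $H_c^{i+n-1}(\Gamma\backslash\cD_n)\cong H_i(\Gamma;\St\otimes\bC)^\vee$, so $\cS_n$ records the Steinberg homology of all congruence subgroups.

The letter $\chi$ always denotes a Hecke character of $F$ of finite order. Let $\cT_{n,\chi}$ be the space of differential forms on the $X_{n,K}$ given by $\chi\circ\det$ times an invariant form; it is written out in \eqref{eq:Forms}. A \emph{letter} is a pair $(m,\ell)$, where $m\geq1$ and the \emph{label} $\ell$ is either a character $\chi$ or, if $m\geq2$, the symbol $\circ$. A \emph{word} of rank $n$ is a sequence of letters $(n_1,\ell_1),\ldots,(n_k,\ell_k)$ with $\sum n_j=n$. It is \emph{reduced} if no two adjacent labels are the same character. We write $\Ind$ for unnormalised smooth induction from a block upper triangular subgroup.

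\begin{thm}\label{thm:Generic}
Let $F$ be any number field.
\begin{enumerate}[(I)]
\item There is a decomposition $\cH_n=\cN_n\oplus\bigoplus_\chi\cT_{n,\chi}$ with $\cN_1=0$. For $n\geq2$ the space $\cN_n^d$ vanishes if $d<r(n-1)$, and is the cuspidal cohomology if $d=r(n-1)$.
\item Put $\cS^i_{n,\circ}:=\cN_n^{i+n-1}$. There are graded summands $\cS_{n,\chi}\subset\cS_n$ and an isomorphism of graded representations
$$\cS_n\cong\bigoplus_{\text{reduced words}}\Ind(\cS_{n_1,\ell_1}\otimes\cdots\otimes\cS_{n_k,\ell_k}).$$
\item If $i<n-1$, then $\cS^i_{n,\chi}$ has no nonzero vector on which $\GL_n(\widehat\cO)$ acts through a character of the determinant.
\end{enumerate}
\end{thm}

\begin{rem}
Part (I) is the analogue for $\widehat X_{n,K}$ of the low-degree theorems for $X_{n,K}$ in \cite{LiSun,BaderSauer}. The relation between $\widehat X_{n,K}$ and automorphic forms was developed by Nair \cite{Nair}. Franke \cite{Franke2} gave a topological model for the summand of the cohomology belonging to the constant function, and the complex in Section \ref{sec:Characters} is a version of it. Products on the Steinberg homology of $\bZ$ and its dual are studied in \cite{AMP,BCGP}.
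\end{rem}

\section{Proof of Theorem \ref{thm:Generic}}

We often use Chevalley's theorem \cite{Chevalley} that every finite index subgroup of $\cO^\times$ is a congruence subgroup. By imposing a further congruence condition on the determinant, it gives a cofinal set of neat $K$ for which each component of $X_{n,K}$ has the form
\begin{equation}\label{eq:Product}
(\Gamma_0\times Z)\backslash\cD_n,
\end{equation}
with $\Gamma_0$ a principal congruence subgroup of some $\SL(M)$ and $Z$ a group of scalars. This is the product of the locally symmetric space of $\Gamma_0$ with a flat torus.

\subsection{The boundary spectral sequence}

We refer to \cite{GHM} for the geometry of $\widehat X_{n,K}$. For a composition $\bn=(n_1,\ldots,n_k)$ of $n$, let $P_\bn$ be the block upper triangular subgroup, and $Y_\bn\subset\widehat X_{n,K}$ be the closure of the union of the strata of that type. It is a disjoint union of reductive Borel--Serre spaces for the Levi quotient, so in the colimit over $K$ its cohomology is $\Ind(\cH_{n_1}\otimes\cdots\otimes\cH_{n_k})$. Intersecting the $Y_\bn$ corresponds to taking common refinements. Their constant sheaves therefore resolve the extension by zero of the constant sheaf on $X_{n,K}$, giving an equivariant spectral sequence
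\begin{equation}\label{eq:SS}
E_1^{k,d}=\bigoplus_{n_1+\cdots+n_k=n}\Ind(\cH_{n_1}\otimes\cdots\otimes\cH_{n_k})^d\Longrightarrow\cS_n^{d+k-n}.
\end{equation}
We call $d+k-n$ the total degree. Differentials increase $k$, and $d_1$ is an alternating sum of restriction maps.

The terms indexed by refinements of a fixed $\bn$ form a subcomplex of the resolution, which calculates the compactly supported cohomology of the open strata of type $\bn$. Its inclusion gives a degree-preserving map
$$\mu_\bn:\Ind(\cS_{n_1}\otimes\cdots\otimes\cS_{n_k})\longrightarrow\cS_n.$$

\subsection{Hecke operators on $\cH_n$}

We use the following theorem of Zucker \cite{Zucker}: for neat $K$ and sufficiently large $p<\infty$, the forms $\omega$ such that $\omega$ and $d\omega$ are locally $L^p$ on $\widehat X_{n,K}$ give a fine resolution of the constant sheaf. (The torus in \eqref{eq:Product} makes no difference to this.) Thus $\cH_n$ is equivariantly isomorphic to $L^p$-cohomology. Write $e_K$ for averaging over $K$.

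\begin{lem}\label{lem:Mixing}
There is a decomposition $\cH_n=\cN_n\oplus\bigoplus_\chi\cT_{n,\chi}$ with $\cN_1=0$, such that for every prime $\fp$ and $y\in\cN_n^K$ we have $e_Kgy\to0$ as $g\to\infty$ in $\SL_n(F_\fp)$.
\end{lem}
\begin{proof}
Regard forms as vector-valued functions on the finite volume space $\bR_{>0}\GL_n(F)\backslash\GL_n(\bA)$. Averaging over $\SL_n(F)\backslash\SL_n(\bA)$ is a bounded projection $E$ of $L^p$ onto the functions of the determinant. It commutes with right translations, and so with $d$. On a component \eqref{eq:Product}, its image is the tensor product of the invariant forms on the first factor with the $L^p$ de Rham complex of the torus. The cohomology of the image is therefore $\bigoplus_\chi\cT_{n,\chi}$. Let $\cN_n$ be the cohomology of the kernel.

By strong approximation, $\SL_n(F_\fp)$ has no nonzero invariant vector in the kernel of $E$ on $L^2$. The Howe--Moore theorem \cite{HM} then says that $g\omega\to0$ weakly in $L^2$ if $E\omega=0$. If $\omega\in L^p$, with $p\geq2$, then the $g\omega$ are bounded in $L^p$, so they also tend to zero weakly in $L^p$. As the $L^p$-cohomology at level $K$ is finite-dimensional, the exact forms are a closed subspace of the closed forms. Sending a closed form to its class is thus a bounded operator of finite rank, so $[e_Kg\omega]\to0$.
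\end{proof}

Let $\rho=(\tfrac{n-1}{2},\ldots,-\tfrac{n-1}{2})$. Call a vector in $\bR^n$ \emph{interior} if its coordinates sum to zero and, for $0<a<n$, any $a$ of them sum to less than
$$\rho_1+\cdots+\rho_a=\tfrac12a(n-a).$$
The interior vectors form the relative interior of the convex hull of the permutations of $\rho$. This set is convex, and is preserved by permutations and by $-1$.

An \emph{eigensystem} of an admissible representation $V$ is a system of eigenvalues, on some $V^K$, of the spherical Hecke algebras at almost all primes. At a prime $\fp$ of norm $q$ it has Satake parameters $\alpha_1,\ldots,\alpha_n$, which we order by decreasing absolute value. Those of the trivial representation are the $q^{\rho_a}$. Call the eigensystem \emph{interior} if $(\log_q|\alpha_a|)_a$ is interior for almost all $\fp$.

\begin{lem}\label{lem:Interior}
Every eigensystem of $\cN_n$ is interior. So is every eigensystem of the cuspidal cohomology, if $n\geq2$.
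\end{lem}
\begin{proof}
The centre acts on cohomology at level $K$ through a finite group, so $|\alpha_1\cdots\alpha_n|=1$. Let $g_a$ be the diagonal matrix having $a$ entries equal to a uniformiser at $\fp$, and the others equal to 1. By Macdonald's formula \cite[V.3]{Mac}, the eigenvalue of $e_Kg_a^m$ for $m\geq1$ is a fixed positive multiple of
$$q^{-ma(n-a)/2}\sum_{|S|=a}\ \prod_{s\in S}\alpha_s^m\prod_{s\in S,\,s'\notin S}\frac{\alpha_s-q^{-1}\alpha_{s'}}{\alpha_s-\alpha_{s'}},$$
interpreted by continuity if some parameters coincide. As $g_a^n$ is a scalar times an element of $\SL_n(F_\fp)$, Lemma \ref{lem:Mixing} shows that this tends to zero as $m\to\infty$ through multiples of $n$.

If $|\alpha_a|>|\alpha_{a+1}|$, then the term $S=\{1,\ldots,a\}$ is nonzero and exponentially dominates the sum of the others. Hence
$$\log_q|\alpha_1\cdots\alpha_a|<\tfrac12a(n-a)$$
for such $a$. Equality holds for $a=0$ and $a=n$. Between consecutive values of $a$ of these kinds the left side is linear and the right side is strictly concave, so the inequality holds for all $0<a<n$. Cusp forms are annihilated by $E$, so the same argument applies to them.
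\end{proof}

\subsection{Separating the words}

We now prove (II). Lemma \ref{lem:Mixing} decomposes the $E_1$-page of \eqref{eq:SS} as a sum over all words of rank $n$, where a letter $(m,\circ)$ contributes $\cN_m$ and a letter $(m,\chi)$ contributes $\cT_{m,\chi}$. Each word has a \emph{reduction}, obtained by merging adjacent letters labelled by the same character.

\begin{lem}\label{lem:Separate}
The summands of two words with different reductions have no eigensystem in common.
\end{lem}
\begin{proof}
A word divides $\{1,\ldots,n\}$ into consecutive blocks. The Satake parameters of its summand are obtained from those of its letters, by multiplying the parameters of the $j$th letter by $q^{c_j}$, where $c_j$ is the mean of $\rho$ on the $j$th block. By Lemma \ref{lem:Interior}, the resulting numbers $\log_q|\alpha|$ lie between the least and greatest values of $\rho$ on that block. So the ordering by absolute value respects the blocks, and we find that
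\begin{enumerate}[(i)]
\item $\log_q|\alpha_1\cdots\alpha_a|\leq\frac12a(n-a)$, with strict inequality precisely when $a$ and $a+1$ lie in the same block and it is labelled $\circ$;
\item $\alpha_a=\chi(\fp)q^{\rho_a}$ if $a$ lies in a block labelled $\chi$.
\end{enumerate}
By (i) the eigensystem determines the blocks labelled $\circ$. By (ii) it determines the label at each remaining position, as a Hecke character is determined by its values at almost all primes. These data determine the reduction.
\end{proof}

Taking generalised eigenspaces at each level, the spectral sequence \eqref{eq:SS} and its abutment split as sums over reduced words $w$. For the word with the single letter $(n,\circ)$ the $E_1$-page is just $\cN_n$, so the corresponding summand of $\cS_n$ is $\cS_{n,\circ}$. By (i) above, for $n\geq2$ it is the whole part of $\cS_n$ with interior eigensystems. We define $\cS_{n,\chi}$ to be the summand for the word with the single letter $(n,\chi)$.

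Now let $w$ be any reduced word, with underlying composition $\bn$. Every word which reduces to $w$ refines $\bn$. Thus $\mu_\bn$ induces an isomorphism on the $w$-parts of the $E_1$-pages, and hence of the abutments. The $w$-part of its source is $\Ind(\bigotimes_j\cS_{n_j,\ell_j})$, which proves (II).

\subsection{Vanishing for $\cN_n$}\label{sec:Vanishing}

Let $n\geq2$. Define $X'_{n,K}$ in the same way as $X_{n,K}$ but using the identity component $K_\infty^\circ$. For neat $K$ it is an oriented manifold, of dimension $D:=\dim\cD_n$. Let $\mathfrak g$ be the Lie algebra of $\GL_n(F\otimes\bR)/\bR_{>0}$, and write $H^*(V)$ for $H^*(\mathfrak g,K_\infty^\circ;V)$.

Let $\pi$ be a unitary automorphic representation of the Levi quotient of $P_\bn$, where $\bn$ has $k$ parts, and let $\lambda\in\bR^n$ be constant on the blocks and have sum zero. Write $I(\pi,\lambda)$ for the normalised induction of $\pi\otimes|\det|^\lambda$. Write $\widetilde I(\pi,\lambda)$ for the result of first tensoring with the polynomial functions on $\mathfrak a\cong\bR^{k-1}$, the Lie algebra of the split centre of the Levi modulo $\bR_{>0}$, and then inducing. It has an exhaustive filtration by copies of $I(\pi,\lambda)$. We use the following four results.

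\begin{enumerate}[(A)]
\item There is an isomorphism
$$\colim_KH^*(X'_{n,K})\cong\bigoplus H^*(\cA_{\pi,\lambda}).$$
The sum is over associate classes of pairs such that $\pi$ is cuspidal and $I(\pi,\lambda)$ has the infinitesimal character of the trivial representation. The space of automorphic forms $\cA_{\pi,\lambda}$ is a quotient of $\widetilde I(\pi,\lambda)$, and the terms with $k=1$ give the cuspidal cohomology. See \cite[Theorem 18]{Franke} and \cite[\S\S1.3--1.4]{FS}.
\item For the pairs in (A), $\pi_\infty$ is tempered. Cuspidal cohomology vanishes below degree $r_1\lfloor n^2/4\rfloor+r_2\binom n2$. See \cite[Lemmes 4.9 and 3.14]{Clozel}.
\item We have $H^*(I(\pi,\lambda))\cong H^*(\widetilde I(\pi,\lambda))\otimes\Lambda^*\mathfrak a^\vee$. This is the calculation of the cohomology of an induced module \cite[III.3.3]{BW}, \cite[\S7.4]{Franke}, together with the fact that the $\mathfrak a$-cohomology of the polynomial functions is $\bC$ in degree 0.
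\item Let $V$ be an irreducible admissible module for a connected semisimple real group with finite centre. If its Langlands exponent lies in the interior of the convex hull of the Weyl orbit of $\rho$, then its relative Lie algebra cohomology vanishes in degrees, and in codegrees, less than the real rank \cite[V.3.3]{BW}. The hypothesis holds for all constituents of a module induced from a tempered one with such an exponent \cite[IV.4.13]{BW}.
\end{enumerate}

We have seen that $\cN_n^d$ is the part of $\colim_KH_c^d(X_{n,K})$ with interior eigensystems. By Poincar\'e duality, to prove (I) it is enough to show the following: if $\cA_{\pi,\lambda}$ has interior eigensystem, then $H^j(\cA_{\pi,\lambda})=0$ for $j>j_0:=D-r(n-1)$, and also for $j=j_0$ if $k\geq2$. (All the terms with $k=1$ have interior eigensystem, by Lemma \ref{lem:Interior}.)

As $\pi$ has unitary central character, averaging the numbers $\log_q|\alpha|$ over each of its blocks gives $-\lambda$. By convexity $\lambda$ is interior. The group $\SL_n(F\otimes\bR)$ has real rank $r(n-1)$. So by (B), (D), and the Hochschild--Serre spectral sequence for the centre, every subquotient of $\widetilde I(\pi,\lambda)$ has vanishing cohomology above degree $j_0$. This applies both to $\cA_{\pi,\lambda}$ and to the kernel of $\widetilde I(\pi,\lambda)\to\cA_{\pi,\lambda}$. It follows that $H^{j_0}(\cA_{\pi,\lambda})$ is a quotient of $H^{j_0}(\widetilde I(\pi,\lambda))$. By (C) the latter embeds in $H^{j_0+k-1}(I(\pi,\lambda))$, which vanishes if $k\geq2$. This proves (I).

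Using (B) once more, we record that
\begin{equation}\label{eq:NRange}
\cS^i_{n,\circ}=0\quad\text{for } i<(r-1)(n-1),
\end{equation}
and that it also vanishes for $i=(r-1)(n-1)$ unless $n=2$, or $n=3$ and $r_2=0$.

\subsection{The letters labelled by characters}\label{sec:Characters}

The tangent space of $\cD_n$ consists of the Hermitian matrices over $F\otimes\bR$, modulo real scalars. Let $\theta_v$ be the tautological matrix of 1-forms at the place $v$. Let $V_j$ have basis the symbols $\mathrm{tr}(\theta_v^{2j-1})$, where $v$ is complex, or $v$ is real and $j$ is odd. For $j=1$ we keep only the combinations which vanish on the real scalars, so $\dim V_1=r-1$. The cohomology rings of $U(n)$ and $U(n)/SO(n)$ give
\begin{equation}\label{eq:Forms}
\cT_{n,\chi}=(\chi\circ\det)\cdot\Lambda^*(V_1\oplus\cdots\oplus V_n)\cdot\prod_{v\text{ real},\ \chi_v\neq1}\mathrm{Pf}(\theta_v^2),
\end{equation}
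where the Pfaffian is zero if $n$ is odd. The forms in $V_j$ vanish for $j>n$. On restricting to block diagonal matrices, traces add and Pfaffians multiply. Thus an invariant form $\omega$ restricts to an invariant form $\omega_\bn$ on $\cD_{n_1}\times\cdots\times\cD_{n_k}$.

\begin{lem}\label{lem:Restrict}
The class of $\omega$ in the cohomology of a component of $\widehat X_{n,K}$ restricts to the class of $\omega_\bn$ on each component $Y$ of $Y_\bn$ which it contains.
\end{lem}
\begin{proof}
Let $P$ be the parabolic subgroup belonging to $Y$. By reduction theory $Y$ has a neighbourhood $U$ whose intersection with $X_{n,K}$ is an open subset of $\Gamma_P\backslash\cD_n$ on which the simple roots of the split centre of $P$ are bounded below, and on which the projection $\cD_n\to\prod_j\cD_{n_j}$ extends to a retraction $\kappa:U\to Y$. The fibres of $\kappa$ have bounded volume. So $\kappa^*$ is a map of Zucker's resolutions, and induces the usual pullback on cohomology.

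Consider the complex of forms on $\cD_n$ which transform under $P(F\otimes\bR)$ by the same sign character as $\omega$. It is a relative Lie algebra complex for $P$, and is graded by the weights of the split centre. The parts of nonzero weight are acyclic by Cartan's homotopy formula, and the part of $\omega$ of weight zero is $\kappa^*\omega_\bn$. Hence $\omega-\kappa^*\omega_\bn=d\eta$ for an $\eta$ in this complex. As $\eta$ has constant norm, it is $L^p$ on $U$.
\end{proof}

Fix $\chi$, and let $B_n$ be the complex $\bigoplus_\bn\cT_{n_1,\chi}\otimes\cdots\otimes\cT_{n_k,\chi}$, with the alternating sum of the maps $\omega\mapsto\omega_\bn$ as differential. We grade it by the total degree $d+k-n$.

\begin{lem}\label{lem:Bar}
We have $H^i(B_n)=0$ for $i<n-1$. If $\chi=1$ and $r\geq2$, then $H^{n-1}(B_n)$ contains a nonzero class with $k=n$.
\end{lem}
\begin{proof}
Let $a$ be the number of real places at which $\chi$ is nontrivial. Put $\delta=1$ if $a=0$, and $\delta=2$ otherwise. By \eqref{eq:Forms}, $B_n$ is dual to the rank $n$ part of the reduced bar complex of the graded-commutative algebra
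$$R=\bigoplus_{m\geq0}\Lambda^*(V_1^\vee\oplus\cdots\oplus V_{\delta m}^\vee)\,z^m,$$
where $z$ has rank $\delta$ and degree $a\delta$. We must show that if $\Tor_k^R(\bC,\bC)$ is nonzero in rank $n$ and degree $d$, then $d+k\geq2n-1$.

The element $z$ is central and is not a zero divisor. In rank $n>0$, the quotient $Q=R/z$ is spanned by monomials involving some $V_j^\vee$ with $j>n-\delta$. It is therefore supported in degrees at least $an+2(n-\delta)+1\geq2n-1$. The bar complex then shows that $\Tor^Q(\bC,\bC)$ is supported where $d+k\geq2n$. There is a change of rings spectral sequence
$$\Tor^Q(\bC,\bC)\otimes\Tor^{\bC[z]}(\bC,\bC)\Longrightarrow\Tor^R(\bC,\bC).$$
Apart from the unit, the second factor has a single class, with $n=\delta$ and $d+k=a\delta+1\geq2\delta-1$. This proves the first claim.

For the second, choose $0\neq u\in V_1^\vee$. Then $R$ retracts onto the free graded-commutative algebra on $z$ and $uz$. The $\Tor$ of this algebra contains the product of the class of $z$ with the $(n-1)$st divided power of the class of $uz$, which has $k=n$ and $d=n-1$.
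\end{proof}

By Lemma \ref{lem:Restrict}, the part of \eqref{eq:SS} converging to $\cS_{n,\chi}$ has $E_1$-page
\begin{equation}\label{eq:ChiPage}
\bigoplus_\bn C^\infty(P_\bn(\bA_f)\backslash\GL_n(\bA_f))\otimes\cT_{n_1,\chi}\otimes\cdots\otimes\cT_{n_k,\chi},
\end{equation}
where $\GL_n(\bA_f)$ acts by translation twisted by $\chi\circ\det$. The group $\GL_n(\widehat\cO)$ acts transitively on each flag variety, with stabiliser having surjective determinant. So the only character of the determinant which can occur in \eqref{eq:ChiPage} is $\chi\circ\det$, and its isotypic part is $B_n$. Thus (III) follows from Lemma \ref{lem:Bar}, which finishes the proof of Theorem \ref{thm:Generic}.

The class in the second part of Lemma \ref{lem:Bar} lies in the last column and in the lowest possible total degree, so it survives. This gives
\begin{equation}\label{eq:Sharp}
(\cS^{n-1}_{n,1})^{\GL_n(\widehat\cO)}\neq0\quad\text{if } r\geq2.
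\end{equation}

\section{Application to number rings: Proof of Theorems \ref{thm:Top} and \ref{thm:Stab}}

\subsection{Counting words}

Let $\psi$ be a character of $\cO^\times$ of finite order, and use Chevalley's theorem to extend it to $\widehat\cO^\times$. For a representation $V$ of $\GL_n(\bA_f)$, write $V[\psi]$ for the subspace on which $\GL_n(\widehat\cO)$ acts by $\psi\circ\det$. Up to replacing $\psi$ by its inverse, which will not matter, $\cS_n^i[\psi]$ is dual to
$$\bigoplus_{\rk(M)=n}H_i(\GL(M);\St(M)\otimes\psi\circ\det).$$
The product of $\SL(M)$ with a central $\bZ^{r-1}$ has finite index in $\GL(M)$, and scalars act trivially on $\St(M)$. So $\cO^\times$ acts on $H_*(\SL(M);\St(M)\otimes\bC)$ through a finite quotient, and
\begin{equation}\label{eq:SL}
H_*(\GL(M);\St(M)\otimes\psi\circ\det)\cong\big(H_*(\SL(M);\St(M))\otimes\psi\big)_{\cO^\times}\otimes\Lambda^*\bC^{r-1}.
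\end{equation}

By the Iwasawa decomposition, Theorem \ref{thm:Generic} (II) gives
\begin{equation}\label{eq:Words}
\cS_n[\psi]\cong\bigoplus_{\text{reduced words}}\cS_{n_1,\ell_1}[\psi]\otimes\cdots\otimes\cS_{n_k,\ell_k}[\psi].
\end{equation}
The characters which occur restrict to $\psi$ on $\widehat\cO^\times$, so any two differ by a character of the narrow class group. By \eqref{eq:Forms} a letter $(1,\chi)$ contributes only if $\chi_\infty=1$, and this forces $\psi$ to be trivial on $\cO^\times$.

Now take $\psi=1$, with the trivial extension, and define
$$S=1+\sum_{n,i}\dim\cS_n^i[1]\,x^nt^i,\qquad S_\chi=1+\sum_{n,i}\dim\cS^i_{n,\chi}[1]\,x^nt^i,$$
$$N=\sum_{n,i}\dim\cS^i_{n,\circ}[1]\,x^nt^i.$$
The usual inclusion-exclusion count of words without equal adjacent labels gives
\begin{equation}\label{eq:Count}
S^{-1}=1-N-\sum_\chi(1-S_\chi^{-1}).
\end{equation}
There are $h$ characters here with $\chi_\infty=1$, namely the characters $\eta$ of $\Pic(\cO)$. Multiplication by the locally constant function $\eta\circ\det$ twists eigensystems by $\eta$. It therefore permutes the summands of \eqref{eq:Words}, multiplying each character label by $\eta$. In particular $S_\eta=S_1$. Putting $N'=N+\sum_{\chi_\infty\neq1}(1-S_\chi^{-1})$, we obtain
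\begin{equation}\label{eq:Series}
S=\frac{S_1}{1-(h-1)(S_1-1)-N'S_1}.
\end{equation}
By (III), the monomials $x^nt^i$ of $S_1$ satisfy $n\leq i+1$, and $S_1=1+x$ at $t=0$.

\subsection{Fields with $r\geq2$}

By \eqref{eq:NRange} and (III), a letter of rank $m\geq2$ contributes to \eqref{eq:Words} only in degrees at least $m-1\geq m/2$. So if $n>2i$, every word contributing to $\cS_n^j[\psi]$ with $j\leq i$ has a letter of rank 1. This has two consequences in that range.

Firstly, $\cS_n^j[\psi]=0$ for $\psi\neq1$. By \eqref{eq:SL}, up to degree $i$ the Poincar\'e series of the Steinberg homology of $\SL(M)$ is that of $\GL(M)$ divided by $(1+t)^{r-1}$.

Secondly, a character $\eta\neq1$ of $\Pic(\cO)$ fixes no contributing word, so acts on $\cS_n^j[1]$ with trace zero. It acts on the summand belonging to $M$ by the scalar $\eta(\Lambda^nM)^{\pm1}$. Hence $H_j(\GL(M);\St(M)\otimes\bC)$ has dimension $\frac1h\dim\cS^j_n[1]$ for every $M$ of rank $n$.

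\begin{proof}[Proof of Theorem \ref{thm:Stab}]
The monomials $x^nt^i$ of $N'$ satisfy $1\leq n\leq2i$. So those of
$$G:=(h-1)(S_1-1-x)+N'S_1$$
satisfy $i\geq1$ and $n\leq2i+1$. Writing $[t^i]$ for the coefficient of $t^i$, equation \eqref{eq:Series} gives
$$[t^i]S=\sum_{m=0}^i\frac{[t^i](S_1G^m)}{(1-(h-1)x)^{m+1}},$$
and the $m$th numerator is a polynomial of degree at most $2i+m+1$. If $h=1$ then $[t^i]S$ is a polynomial of degree at most $3i+1$, which proves (ii).

If $h\geq2$, then for $n>2i$ the coefficient of $x^n$ in the $m$th term is $(h-1)^n$ times a polynomial in $n$ of degree at most $m$. The numerator for $m=i$ is $(1+x)([t]G)^i$. The polynomial $[t]G$ has non-negative coefficients, and contains the term $(h-1)(r-1)x$ coming from $V_1$. So this numerator does not vanish at $x=1/(h-1)$, and the polynomial in $n$ has degree exactly $i$. Dividing by $h(1+t)^{r-1}$ changes neither this degree nor the range of $n$, which proves (i).

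In case (iii), at most one character occurs for each $\psi$. So a reduced word with $s$ letters labelled $\circ$ has at most $s+1$ other letters. A letter $(m,\circ)$ contributes in degrees at least $3(m-1)\geq m+1$, and a letter $(m,\chi)$ in degrees at least $m-1$. Thus $\cS_n^i[\psi]=0$ for $i<n-1$ and all $\psi$. The claim follows from \eqref{eq:SL} and \eqref{eq:Sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Top}]
If $r\geq2$ then at $t=0$ equation \eqref{eq:Series} reads $S=(1+x)/(1-(h-1)x)$. The coefficient of $x^n$ is $h(h-1)^{n-1}$, and we have seen that it is shared equally between the $h$ modules.

If $F$ is imaginary quadratic, then by Section \ref{sec:Vanishing} the only letter labelled $\circ$ which contributes in degree 0 is $(2,\circ)$, and it contributes the cuspidal cohomology $H^1_\cusp$. For $\psi=1$ we have $N'=N=b_1x^2$ at $t=0$, and \eqref{eq:Series} gives the first term of the formula. For $\psi\neq1$ no character occurs, as $\chi_\infty$ is always trivial. So \eqref{eq:Words} gives the series $b_\psi x^2/(1-b_\psi x^2)$. Summing over $\psi$ and using \eqref{eq:SL} finishes the proof.
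\end{proof}

\begin{rem}\label{rem:EachM}
Let $F$ be imaginary quadratic and $\eta\neq1$ be a character of $\Pic(\cO)$. Weight the term of each $M$ by $\eta(\Lambda^{\rk(M)}M)$, both in the sum in Theorem \ref{thm:Top} and in the definition of $b_\psi$, and call the weighted numbers $b_{\psi,\eta}$. Only the words labelled entirely by $\circ$ are fixed by $\eta$, so the weighted sum is $\sum_\psi b_{\psi,\eta}x^2/(1-b_{\psi,\eta}x^2)$. Fourier inversion now gives the dimension for each $M$.
\end{rem}

\section{Proof of Theorem \ref{thm:Congruence}}

We need the following form of Lemma \ref{lem:Bar} at arbitrary level.

\begin{lem}\label{lem:Level}
In total degrees $\leq0$, the cohomology of \eqref{eq:ChiPage} is concentrated in bidegree $(k,d)=(n,0)$.
\end{lem}
\begin{proof}
For a composition $\mathbf m$ and a vector space $W$, let $W_{\mathbf m}$ be the functor on compositions which has value $W$ on the refinements of $\mathbf m$ and is zero elsewhere. We claim that for each prime $\fp$ the functor
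$$\bn\longmapsto C^\infty(P_\bn(F_\fp)\backslash\GL_n(F_\fp))$$
has a finite filtration with quotients of this form.

Let $B$ be the Borel subgroup, choose a total order on the Weyl group refining the Bruhat order, and filter functions by the first cell $BwB$ on which they are nonzero. If $w$ is not the shortest element of its coset for the Weyl group of $P_\bn$, then the quotient for $w$ is zero. If it is the shortest, then $P_\bn\backslash P_\bn wB\cong B\backslash BwB$ and the quotient is $C_c^\infty(B\backslash BwB)$. The second case occurs precisely for the refinements of one composition, determined by the descents of $w$. This proves the claim.

Functors of the form $W_{\mathbf m}$ are closed under tensor product. So \eqref{eq:ChiPage} is a filtered colimit, over finite sets of primes, of complexes having finite filtrations with quotients $W\otimes B_{m_1}\otimes\cdots\otimes B_{m_s}$. By Lemma \ref{lem:Bar} such a quotient has cohomology only in total degrees at least $\sum_j(m_j-1)$. This is positive unless all $m_j=1$. In that case $k=n$ and the total degree is $d$.
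\end{proof}

By the K\"unneth theorem and exactness of induction, the same conclusion holds for the part of \eqref{eq:SS} belonging to any reduced word labelled entirely by characters. These words account for the whole row $d=0$, because $\cN_m^0=0$. The edge map $E_2^{n,0}\to\cS_n^0$ is therefore an isomorphism onto the sum of their summands. If $r\geq2$ then by \eqref{eq:NRange} this is all of $\cS_n^0$.

On a component $\Gamma'\backslash\cD_n$ of $X_{n,K}$, the row $d=0$ is the augmented cochain complex of $\Gamma'\backslash T(M)$. The edge map evaluates a $\Gamma'$-invariant function on chambers against the cycles of $T(M)$, so it is dual to the natural map $H_0(\Gamma';\St(M))\to\widetilde H_{n-2}(\Gamma'\backslash T(M))$. This proves (i) for the groups $\Gamma_0\times Z$ of \eqref{eq:Product}. Scalars act trivially on $T(M)$, so it holds for $\Gamma_0$. A general congruence subgroup $\Gamma$ contains such a $\Gamma_0$ as a normal subgroup, and we take coinvariants for the finite group $\Gamma/\Gamma_0$.

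For (ii), let $K$ be the principal congruence subgroup of level $m$. Then $X_{n,K}$ consists of $c$ copies of $\Gamma_n(m)\backslash\cD_n$. Induction from $P_\bn$ multiplies the dimension of the level $m$ invariants by $f_n/(f_{n_1}\cdots f_{n_k})$. So \eqref{eq:Count} holds for the invariants in degree 0, if each $x^n$ is replaced by $x^n/f_n$.

By Section \ref{sec:Vanishing} we now have $N=c\sum\beta_nx^n/f_n$. The characters which contribute in degree 0 are the $c$ even Dirichlet characters modulo $m$. For each of these, Lemma \ref{lem:Level} shows that the coefficient of $x^n$ in $S_\chi$ is the Euler characteristic $\sum_\bn(-1)^{n-k}/(f_{n_1}\cdots f_{n_k})$. Thus $S_\chi^{-1}=1+\sum_{n\geq1}(-x)^n/f_n$, and substituting in \eqref{eq:Count} gives (ii).

\section{Proof of Theorem \ref{thm:ImagQuad}}

Let $F$ be imaginary quadratic. The estimate \eqref{eq:NRange} is now empty, but at level 1 it can be improved using the unit $-1$.

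\begin{lem}\label{lem:Parity}
If $\cS^i_{n,\circ}[1]\neq0$ then $n\leq3i+3$.
\end{lem}
\begin{proof}
As in Section \ref{sec:Vanishing}, there is a cuspidal pair $(\pi,\lambda)$, with $\lambda$ interior, such that $H^{D-(i+n-1)}(\cA_{\pi,\lambda})[1]\neq0$. By \cite[Theorem 14]{Franke}, $\cA_{\pi,\lambda}$ has a finite filtration whose quotients are sums of summands of modules $\widetilde I(\Pi,\lambda')$, where $\Pi=\Pi_1\otimes\cdots\otimes\Pi_k$ lies in the discrete spectrum of a Levi subgroup and has the given cuspidal support. One of these modules has cohomology in that degree, with $\Pi$ unramified at all finite places. By (C),
\begin{equation}\label{eq:Nonzero}
H^{D-(i+n-1)+(k-1)}(I(\Pi,\lambda'))\neq0.
\end{equation}

By \cite{MW}, $\Pi_j$ is the residual representation built from $m_j$ shifts of a cuspidal representation of $\GL_{s_j}$, where $n_j=m_js_j$. By (B), $\Pi_{j,\infty}$ is then induced from a unitary character of $\GL_{m_j}(\bC)^{s_j}$. So $I(\Pi,\lambda')_\infty$ is induced from a character of a parabolic subgroup $P$. It is a subquotient of a principal series with characters $z^a\bar z^b$, where $a$ and $b$ each run once through the coordinates of $\rho$. The $n$ numbers $(a+b)/2$ are the coordinates of $\lambda$.

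Form a graph on these $n$ pairs by joining $(a,b)$ to $(a',b')$ when $(a-a')(b-b')<0$. This is the inversion graph of a permutation. If it were disconnected, then for some $0<m<n$ the $m$ largest $a$'s would be paired with the $m$ largest $b$'s, and $\lambda$ would not be interior. So it is connected. Let it have $e$ edges and first Betti number $\beta=e-n+1$.

Each factor $\GL_{m_j}(\bC)$ gives a \emph{class} of vertices $\{(a+u,b+u):0\leq u<m_j\}$. The vertices in a class are not joined to each other, and all have the same neighbours. Each edge gives two roots in the complexified nilradical of $P$, one positive and one negative on the infinitesimal character. By \cite[III.3.3]{BW}, the cohomology of the induced module is that of the Levi, shifted by the number of roots in the nilradical of one given sign. It therefore vanishes above degree $D-e$, and \eqref{eq:Nonzero} gives
$$i\geq k-1+\beta.$$
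It remains to show that $\beta\geq n-3k$, for then $n\leq3(k+\beta)\leq3i+3$.

If $s_j\geq2$, then the classes of $\Pi_j$ all have the same mean value of $a+b$, so they span a complete multipartite graph. If $s_j=1$, then $\Pi_j$ is an unramified Hecke character, so its archimedean component is trivial on $-1$ and $a-b$ is even. The valence of $(a,b)$ is congruent to $a-b$ modulo 2, so is at least 2.

Delete vertices one at a time until each class has at most two left. By the previous paragraph each vertex has valence at least 2 when it is deleted. The graph stays connected, as its class survives. So each deletion lowers the first Betti number by at least 1. Suppose that $n_j'$ vertices of $\Pi_j$ remain. If $s_j=1$ then $n_j'\leq2$. Otherwise they span a connected subgraph with at least $(n_j')^2/4\geq2n_j'-4$ edges. In either case they span a subgraph with first Betti number at least $n_j'-3$. These subgraphs are disjoint, so $\beta\geq n-3k$.
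\end{proof}

As $\GL_n(\bC)$ is connected, duality gives $H^{\nu-i}(\GL(M))\cong H_i(\GL(M);\St(M)\otimes\bC)$. By Lemma \ref{lem:Parity} each $[t^i]N$ is a polynomial, and $N'=N$. Expanding \eqref{eq:Series} in powers of $t$ gives the first claim of Theorem \ref{thm:ImagQuad}.

Suppose that $h=1$. By Jansen \cite[\S10]{Jansen}, the first rational homology of the reductive Borel--Serre space of $\cO^2$ is already stable, so it is $K_1(\cO)\otimes\bQ=0$. The fundamental group of this space is $\GL_2(\cO)$ modulo its unipotent elements \cite{CJ}. Cuspidal classes in $H^1$ vanish on unipotent elements, so $b_1=0$. A word contributing in degree $i$ therefore has $s\leq i$ letters labelled $\circ$, and at most $s+1$ other letters. By Lemma \ref{lem:Parity} and (III), its rank is at most $3i+3s+(s+1)\leq7i+1$. This proves the second claim.

\section{Some examples}\label{sec:Examples}

\noindent\textbf{Codimension 1.} Suppose that $r\geq3$. Then $[t]N=0$ by \eqref{eq:NRange}. An unramified $\chi$ is nontrivial at an even number of real places, so \eqref{eq:Forms} and (III) show that $[t]N'=0$ too. The complexes $B_1$ and $B_2$ give $[t]S_1=(r-1)(x+x^2)$. From \eqref{eq:Series} we find that for $n\geq3$
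$$\dim H^{\nu-1}(\SL(M);\bQ)=(r-1)(n-1)\,h\,(h-1)^{n-2}.$$

\vspace{1ex}

\noindent\textbf{The field $\bQ(\sqrt{29})$.} This has class number 1. The base change of a weight 2 newform of level 29 and quadratic character is a Hilbert cusp form of level 1 and parallel weight 2, so $\cS^1_{2,\circ}[1]\neq0$. The reduced word $(1,1),(2,\circ),(1,1),\ldots,(2,\circ),(1,1)$ with $i$ letters labelled $\circ$ then contributes in rank $3i+1$ and degree $i$. The lower degrees vanish by Theorem \ref{thm:Stab} (ii), so by \eqref{eq:SL}
$$H^{\nu-i}(\SL_{3i+1}(\cO);\bQ)\neq0\quad\text{for all } i.$$

\vspace{1ex}

\noindent\textbf{The fields $\bQ(\sqrt{-43})$, $\bQ(\sqrt{-67})$, $\bQ(\sqrt{-163})$.} Here $h=1$ and $b_1=0$. For the nontrivial character $\psi$ of $\{\pm1\}$, the number $b_\psi=\dim H^\nu(\SL_2(\cO);\bQ)$ is $1$, $2$, and $6$ respectively \cite{MPWY}. By Theorem \ref{thm:Top}, $H^\nu(\SL_n(\cO);\bQ)$ vanishes for odd $n\geq3$ and has dimension $b_\psi^{n/2}$ for even $n$. The lower bounds of \cite{MPWY} are therefore equalities.

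\vspace{1ex}

\noindent\textbf{Levels 5 and 7.} For $m=5$ we have $\beta_2=\beta_3=0$, and Theorem \ref{thm:Congruence} (ii) gives $t_2=11$, $t_3=621$, and $t_4=176331$, in agreement with \cite{MPP}. For $m=7$, the first prime level at which the Lee--Szczarba conjecture fails, we have $\beta_2=6$ and the formula gives $t_2=29$ and $t_3=5815+\beta_3$.

\end{document}
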